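\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathcal{L}}
\newcommand\EE{\mathcal{E}}
\newcommand\FF{\mathcal{F}}
\newcommand\DD{\mathcal{D}}
\newcommand\TT{\mathcal{T}}
\newcommand\A{{\bf A}}
\newcommand\one{\mathbf{1}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Dispersive estimates for any number of anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles in the plane which interact through Aharonov-Bohm potentials. The interaction is scaling-critical and singular on intersecting subspaces, and for $N\geq3$ no formula for the propagator is known. We prove that the Schr\"odinger and wave flows satisfy the $L^1\to L^\infty$ decay estimates of the free equations, for every $N$ and all masses and fluxes. We also prove that the wave operators are bounded on $L^p$ for $1<p<\infty$. Both results hold for any finite arrangement of solenoids along linear subspaces of codimension two in $\R^n$.
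\end{abstract}
\maketitle

\begin{center}
\begin{minipage}{120mm}
{\small{\bf Key Words:} Decay estimates, anyons, Aharonov-Bohm field, many-body Hamiltonian, wave operators}\\
{\small{\bf AMS Classification:} 35Q40, 42B37, 81U10.}
\end{minipage}
\end{center}

\section{Introduction}

This paper is about the time decay of solutions to
\[
i\partial_tu=\LL u\qquad\text{and}\qquad \partial_{tt}u+\LL u=0,\qquad (t,x)\in\R\times\R^n,
\]
where $\LL$ describes several intersecting solenoids. Let $\EE$ be a finite family of distinct two-dimensional subspaces of $\R^n$, $n\geq2$. For $E\in\EE$, let $x^E$ be the orthogonal projection of $x$ on $E$, and let $\theta_E(x)$ be the polar angle of $x^E$. We set
\begin{equation}\label{def:L}
\LL=(i\nabla+\A)^2,\qquad \A=\sum_{E\in\EE}\alpha_E\nabla\theta_E,\qquad\alpha_E\in\R\setminus\Z.
\end{equation}
The potential $\A$ is homogeneous of degree $-1$, and it is singular on $\Sigma=\bigcup_EE^\perp$. We always take the Friedrichs extension from $C_c^\infty(\R^n\setminus\Sigma)$. Integer fluxes are left out because a gauge transformation removes them. The class \eqref{def:L} contains:
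\begin{itemize}
\item the {\it Aharonov-Bohm} Hamiltonian, for which $n=2$ and $\EE=\{\R^2\}$;
\item the Hamiltonian of $N$ {\it anyons} \cite{LM,W,LS}, possibly with an external solenoid,
\begin{equation}\label{anyons}
\sum_{j=1}^N\frac1{m_j}\Big(i\nabla_{x_j}+\sum_{k\neq j}\alpha_{jk}\frac{(x_j-x_k)^\perp}{|x_j-x_k|^2}+\alpha_j\frac{x_j^\perp}{|x_j|^2}\Big)^2,\qquad x_j\in\R^2,
\end{equation}
where $m_j>0$ and $\alpha_{jk}=\alpha_{kj}$. It has the form \eqref{def:L} in the variables $\sqrt{m_j}\,x_j$, with $n=2N$.
\end{itemize}
The known results fall into two groups.\vspace{0.2cm}

\noindent
{\bf One particle.} For a single solenoid, the $L^1\to L^\infty$ estimate is due to Fanelli, Felli, Fontelos and Primo \cite{FFFP} for the Schr\"odinger equation, and to Fanelli, Zhang and Zheng \cite{FZZ} for the wave equation; see also \cite{GYZZ}. The paper \cite{FZZ}, which is the starting point of the present one, sums the angular expansion of the propagator into a geometric and a diffractive term. The $L^p$ theory of wave operators goes back to Yajima \cite{Y}. It was extended to critical electromagnetic potentials in the plane by Fanelli, Su, Wang, Zhang and Zheng \cite{FSWZZ} and by D'Ancona, Gao and Zhang \cite{DGZ}. In higher dimensions, Beceanu and Kwon \cite{BK} treat short-range magnetic potentials in $\R^3$, and Jia and Zhang \cite{JZ} treat critical potentials with smooth angular part. For several fixed solenoids in the plane, Yang and Zhang \cite{YZ} proved Strichartz estimates.

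\noindent
{\bf Several particles.} Hong \cite{H} proved Strichartz estimates for small electric interactions. Critical interactions have been studied for two particles, where the variables separate; see \cite{WXZZ,QS} and the references there. For three or more anyons the angular operator is itself singular, and its spectrum is not explicit. Moreover, a collision changes the phase by an amount of order one at every energy, so the interaction never becomes a small perturbation. We know of no published pointwise decay estimate or $L^p$ bound for wave operators in this case.\vspace{0.2cm}

We obtain both. As in \cite{FZZ}, the data of the wave equation are measured in Besov spaces adapted to the operator.

\begin{definition}
Fix $\varphi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\Z}\varphi(2^{-j}\mu)=1$ for $\mu>0$. We put
$\|f\|_{\dot{\mathcal B}^s_{1,1,\A}}=\sum_{j\in\Z}2^{js}\|\varphi(2^{-j}\sqrt\LL)f\|_{L^1}$.
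\end{definition}

\begin{theorem}\label{thm:disp}
Let $\LL$ be given by \eqref{def:L}. There is a constant $C$ such that, for all $t\neq0$,
\begin{align}
\|e^{-it\LL}f\|_{L^\infty(\R^n)}&\leq C|t|^{-\frac n2}\|f\|_{L^1(\R^n)},\label{dis-s}\\
\|e^{it\sqrt\LL}f\|_{L^\infty(\R^n)}+\Big\|\frac{\sin(t\sqrt\LL)}{\sqrt\LL}g\Big\|_{L^\infty(\R^n)}&\leq C|t|^{-\frac{n-1}2}\Big(\|f\|_{\dot{\mathcal B}^{\frac{n+1}2}_{1,1,\A}}+\|g\|_{\dot{\mathcal B}^{\frac{n-1}2}_{1,1,\A}}\Big).\label{dis-w}
\end{align}
In particular, the Schr\"odinger kernel of the $N$-anyon Hamiltonian \eqref{anyons} is bounded by $C|t|^{-N}$.
\end{theorem}

\begin{remark}
The rate in \eqref{dis-s} is exact, by scaling. For $n=2$, the estimate for $g$ in \eqref{dis-w} is \cite[Theorem 1.1]{FZZ}. The transversal potentials of \cite{FZZ} are gauge equivalent to Aharonov-Bohm potentials, so they may be used on each plane $E$ in Theorem \ref{thm:disp}. For identical anyons one restricts to symmetric or antisymmetric functions.
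\end{remark}

The proof rests on a second result.

\begin{theorem}\label{thm:wave}
Let $\LL$ be given by \eqref{def:L}. The wave operators
$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{it\LL}e^{it\Delta}$
and their inverses are bounded on $L^p(\R^n)$ for every $1<p<\infty$.
\end{theorem}

\begin{remark}
The existence and unitarity of $W_\pm$ follow from separation of variables; see \eqref{Omega}. Since $F(\LL)=W_+F(-\Delta)W_+^{-1}$, every $L^p\to L^q$ bound for a function of $-\Delta$, with $1<p,q<\infty$, holds for the same function of $\LL$. This covers uniform resolvent estimates, Bochner-Riesz means and fixed-time estimates for waves.
\end{remark}

\begin{remark}
The constants depend on $\EE$ and on the fluxes, hence on $N$. We do not treat electric potentials or other self-adjoint extensions.
\end{remark}

We do not compute any diffracted wave. Away from the origin, $\LL$ is locally gauge equivalent to an operator with fewer planes, and we argue by induction on the number of planes. The conformal symmetry of $\LL$ moves a wave past the origin in a bounded number of such local steps, and this gives Theorem \ref{thm:wave} (Section 3). That theorem yields pointwise bounds with an arbitrarily small power loss. In Section 4 we show that a large change of momentum gains a fixed power. In Section 5 this gain removes the loss, because a given classical trajectory has only boundedly many time scales at which its relation to the solenoids changes.

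Several tools come from earlier work: the conformal symmetry \cite{J,FFFP}, the splitting into incoming and outgoing states \cite{E}, the use of finite speed of propagation in the functional calculus \cite{CGT}, and semiclassical time steps \cite{BGT}. We also use the observation that a multiplier conjugated by the free flow acts on $L^p$ \cite{JSS}, and we measure the regularity of a symbol by commutators, as in \cite{B}.

\section{Analysis of the operator $\LL$}

We write $D=-i\nabla$ and $\|\cdot\|_p$ for the $L^p$ norm. An operator norm without subscript is the norm on $L^2$, and $O(h^\infty)$ refers to this norm. A subscript $0$ on an operator indicates the free case $\EE=\emptyset$. We fix an even $\chi\in C_c^\infty((-2,2))$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$, and we write $\chi(x)=\chi(|x|)$. A {\it symbol} is a function with $|\partial^\gamma\omega(x)|\leq C_\gamma\langle x\rangle^{-|\gamma|}$ for all $\gamma$. Finally,
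\[
U(t)=e^{-it\LL/2},\qquad M_\lambda=e^{i\lambda|x|^2/2},\qquad\Lambda_rf(x)=r^{-n/2}f(x/r).
\]

\subsection{Spectral properties and conformal symmetry}
The diamagnetic inequality $|e^{-t\LL}f|\leq e^{t\Delta}|f|$ holds for the Friedrichs extension; see \cite{HS,MOR}. Since $x\cdot\A=0$, we have $\LL=-\partial_r^2-\frac{n-1}r\partial_r+r^{-2}L_{\A}$, where $L_\A$ is the Friedrichs magnetic Laplacian on $\mathbb S^{n-1}\setminus\Sigma$. By the diamagnetic inequality on the sphere, $L_\A$ has an orthonormal basis of eigenfunctions $\psi_j$, with eigenvalues $0\leq\mu_1\leq\mu_2\leq\cdots$. Put $\nu_j=(\mu_j+(n-2)^2/4)^{1/2}$. A zero mode would be parallel, which is impossible when some holonomy $e^{2\pi i\alpha_E}$ differs from $1$. Hence $1+\nu_1>n/2$ if $\EE\neq\emptyset$.

The Hankel transforms define a unitary operator $\FF$ by
\[
\FF(f\psi_j)(r\omega)=e^{-i\pi(\nu_j+1)/2}\psi_j(\omega)\int_0^\infty(r\rho)^{-\frac{n-2}2}J_{\nu_j}(r\rho)f(\rho)\rho^{n-1}\,d\rho .
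\]
Thus $\FF_0$ is $e^{-i\pi n/4}$ times the unitary Fourier transform. We have $\FF^{\pm1}\sqrt\LL=|x|\FF^{\pm1}$ and $\FF\Lambda_r=\Lambda_{1/r}\FF$. The operator $\FF^2$ acts only on the angular variable, multiplying $\psi_j$ by $e^{-i\pi(\nu_j+1)}$. Weber's integral gives the representation formula of \cite{FFFP},
\begin{equation}\label{rep}
U(\pm t)=M_{\pm1/t}\Lambda_t\FF^{\pm1}M_{\pm1/t},\qquad t>0.
\end{equation}
From $|J_\nu(z)|\leq2z^\nu$, taking the Hilbert-Schmidt norm on each mode when $rr'\leq1$, we get
\begin{equation}\label{small}
\|\one_{|x|\leq r}\FF\one_{|x|\leq r'}\|\leq C(rr')^{1+\nu_1},\qquad r,r'>0.
\end{equation}

Let $\Omega(t)=U_0(-t)U(t)$ and $\Omega(t,s)=\Omega(t)\Omega(s)^{-1}$. By \eqref{rep},
\begin{equation}\label{Omega}
\Omega(t)=M_{-1/t}\Omega_\pm M_{1/t}\quad(\pm t>0),\qquad\Omega_+=\FF_0^{-1}\FF,\quad\Omega_-=\FF_0\FF^{-1}.
\end{equation}
Letting $t\to\pm\infty$ shows that $W_\pm=\Omega_\pm^{-1}=\Omega_\pm^*$. Since $U(t)=\FF^{-1}M_{-t}\FF$, we also have
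\begin{equation}\label{inversion}
\FF_0\Omega(t,s)\FF_0^{-1}=\Omega(-1/t,-1/s),\qquad\FF\Omega(t)^{-1}\FF_0^{-1}=M_t\Omega_-^{-1}M_{-t},\qquad s,t>0.
\end{equation}

For $e=(e_0,e_1)\in\R^2$ we define the operator $R_e=|e_0x+e_1(D-\A)|$ by
\[
R_{(e_0,0)}=|e_0||x|,\qquad R_e=|e_1|M_{-e_0/e_1}\sqrt\LL\,M_{e_0/e_1}\quad(e_1\neq0).
\]
By \eqref{rep}, $R_{(1,t)}=U(-t)|x|U(t)$. It follows that
\begin{equation}\label{cov}
\begin{gathered}
U(-t)R_eU(t)=R_{(e_0,e_1+te_0)},\qquad M_{-\lambda}R_eM_\lambda=R_{(e_0+\lambda e_1,e_1)},\\
\Lambda_r^{-1}R_e\Lambda_r=R_{(re_0,e_1/r)}.
\end{gathered}
\end{equation}
These substitutions generate $SL_2(\R)$. The operator $\FF^2$ commutes with every $R_e$. Complex conjugation reverses the fluxes, and turns $\FF,\Omega(t),\Omega_\pm,R_{(e_0,e_1)}$ into $\FF^{-1},\Omega(-t),\Omega_\mp,R_{(e_0,-e_1)}$.

\subsection{Littlewood-Paley theory and finite speed of propagation}
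We recall three standard consequences of the diamagnetic inequality \cite{CGT,DOS,S}. Let $\phi\in C_c^\infty(\R)$ be even. First,
\begin{equation}\label{kernel}
|\phi(h\sqrt\LL)(x,y)|\leq C_Nh^{-n}\langle(x-y)/h\rangle^{-N},\qquad h>0,\ N\geq0.
\end{equation}
So $\phi(R_e)$ and $\FF\phi(R_e)\FF^{-1}$ are dominated by the maximal function, uniformly in $e$. Second, if $0\notin\supp\phi$ and $h$ runs over a geometric sequence, then $\|(\sum_h|\phi(h\sqrt\LL)f|^2)^{1/2}\|_p\lesssim\|f\|_p$ for $1<p<\infty$. Third, if $m$ is even and $\supp\hat m\subset[-r,r]$, then $m(\sqrt\LL)$ has {\it radius} $r$, by which we mean that it enlarges supports by at most $r$.

Suppose $\supp\phi\subset[-\beta,\beta]$, $|\lambda|\leq2$ and $d>0$. By nonstationary phase, the Fourier transform of $e^{-i\lambda h\mu^2/2}\phi(h\mu)$ has $L^1$ norm $O(h^\infty)$ on $\{|y|\geq|\lambda|\beta+d/2\}$. Truncating it gives
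\begin{equation}\label{speed}
U(\lambda h)\phi(h\sqrt\LL)=m(\sqrt\LL)+O(h^\infty),\qquad\supp\hat m\subset\{|y|\leq|\lambda|\beta+d\},
\end{equation}
with $m$ independent of $\LL$. This yields a triangle inequality for the operators $R_e$.

\begin{lemma}\label{lem:tri}
Let $\phi,\beta,\lambda,d$ be as above, and let $|\det(e,e')|\leq h$. If $I,I'\subset[0,\infty)$ and $\dist(I,I')>|\lambda|\beta+d$, then
$\one_{I'}(R_{e+\lambda e'})\,\phi(R_{e'})\,\one_I(R_e)=O(h^\infty)$.
\end{lemma}

\begin{proof}
If $\det(e,e')=0$, the three factors commute and the product vanishes. Otherwise \eqref{cov} reduces us to $e=(1,0)$ and $e'=(0,h')$ with $|h'|\leq h$. The operator is then $U(-\lambda h')\one_{I'}(|x|)U(\lambda h')\phi(h'\sqrt\LL)\one_I(|x|)$, and \eqref{speed} applies.
\end{proof}

To compare $\LL$ with $-\Delta$ we use the cutoff $\Theta_\epsilon=\prod_{E\in\EE}(1-\chi(x^E/\epsilon))$, $0<\epsilon\leq1$. On its support $|\partial^\gamma\A|\lesssim\epsilon^{-1-|\gamma|}$, and $\{\Theta_\epsilon\neq1\}$ meets each unit ball in a set of measure $O(\epsilon^2)$.

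\begin{lemma}\label{lem:L2}
Let $\{H,H'\}=\{\LL,-\Delta\}$, $k>0$ and $L\geq1$. Then
$\|\one_{[Lk,\infty)}(\sqrt{H'})\one_{[0,k]}(\sqrt H)\|\leq CL^{-1/2}$.
\end{lemma}

\begin{proof}
By scaling, $k=1$. Let $u=\one_{[0,1]}(\sqrt H)u$ have norm $1$. By \eqref{kernel}, $|u|^2\lesssim\langle\cdot\rangle^{-n-1}*|u|^2$, so $\|u-\Theta_\epsilon u\|_2\lesssim\epsilon$. The function $\Theta_\epsilon u$ lies in both form domains, and $\|\sqrt{H'}\Theta_\epsilon u\|_2\lesssim1/\epsilon$. The norm is therefore $O(\epsilon+(L\epsilon)^{-1})$. Take $\epsilon=L^{-1/2}$.
\end{proof}

\subsection{Local models}\label{sec:local}
If the planes of $\EE$ span a proper subspace $F$, then $\LL=\LL^F-\Delta_{F^\perp}$, and $\Omega(t)$, $\Omega_\pm$ act only on the variable in $F$. In both of our inductions we may thus assume that the planes span $\R^n$.

Then $\{E\in\EE:y^E=0\}$ is a proper subfamily for every $y\neq0$. The other angles $\theta_E$ have smooth branches, homogeneous of degree zero, in a conic neighbourhood of $y$. By compactness of the sphere, there are $0<\eta<1/20$ and finitely many proper subfamilies $\EE_\iota$, with symbols $\omega_\iota$ and $G_\iota$, such that
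\[
\sum_\iota\omega_\iota=1-\chi,\qquad|G_\iota|=1,\qquad D-\A=G_\iota(D-\A_\iota)\overline{G_\iota}\ \text{ on }\Gamma_\iota.
\]
Here $\Gamma_\iota$ is the $10\eta$-neighbourhood of $\supp\omega_\iota$, and the subscript $\iota$ marks the objects attached to $\EE_\iota$. Finite speed of propagation and uniqueness for the wave equation give
\begin{equation}\label{local}
m(\sqrt\LL)f=G_\iota\,m(\sqrt{\LL_\iota})\,\overline{G_\iota}f,
\end{equation}
whenever $\supp\hat m\subset[-r,r]$ and the closed $r$-neighbourhood of $\supp f$ lies in $\Gamma_\iota$.

We will also use the identity
\begin{equation}\label{mikhlin}
U_0(-t)\,\omega(x/\beta)\,U_0(t)=M_{-1/t}\,\omega(tD/\beta)\,M_{1/t}.
\end{equation}
If $\omega$ is a symbol, then $\omega(tD/\beta)$ is a Mikhlin multiplier, uniformly in $t$ and $\beta$.

\section{Proof of Theorem \ref{thm:wave}}

By duality it suffices to bound $\Omega_\pm$ on $L^p$ for all $1<p<\infty$. We use induction on the number of planes, for all dimensions and fluxes at once. The case $\EE=\emptyset$ is trivial. So assume that the planes span $\R^n$ and that the theorem holds for each $\LL_\iota$. Complex conjugation turns each statement about $\Omega_+$ into one about $\Omega_-$.

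\subsection{A bound with loss}

\begin{lemma}\label{lem:crude}
For each $1<p<\infty$ there is $N$ such that
$\|\Omega_+g\|_p\lesssim\|\langle x\rangle^{2N}g\|_2+\|(1+\LL)^Ng\|_2$.
\end{lemma}

\begin{proof}
Put $u=\FF g$. The right-hand side is the same for $u$ as for $g$, and we normalize it to be $1$. We must bound $\FF_0^{-1}u$ in $L^p$. For $p\geq2$ the Hausdorff-Young inequality does this, so let $p<2$.

Choose an even $\Phi$ with $\Phi(\mu)\simeq\langle\mu\rangle^{-n}$ and $\supp\hat\Phi\subset[-\eta,\eta]$; for instance, convolve $\langle\mu\rangle^{-n}$ with a nonnegative band-limited Schwartz function. The induction hypothesis and H\"older's inequality give
\[
\|\FF_0^{-1}\Phi(\sqrt{\LL_\iota})v\|_p\lesssim\|\Phi(|x|)\FF_\iota^{-1}v\|_p\lesssim\|v\|_2 .
\]
Let $u_j=(\chi(2^{-j-2}x)-\chi(2^{-j-1}x))u$ and $v_j=\Phi(2^j\sqrt\LL)^{-1}u$, for $j\in\Z$. By the adjoint of \eqref{local},
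\[
u_0=\big(\chi(x/4)-\chi(x/2)\big)\sum_\iota\omega_\iota G_\iota\Phi(\sqrt{\LL_\iota})\overline{G_\iota}\one_{|x|\leq9}v_0 .
\]
Multiplication by a test function is bounded on $\FF_0L^p$. After rescaling we obtain
\[
\|\FF_0^{-1}u_j\|_p\lesssim2^{-jn(\frac1p-\frac12)}\|v_j\|_{L^2(|x|\leq9\cdot2^j)} .
\]
For $j\leq0$, the diamagnetic inequality gives $\|v_j\|_\infty\lesssim\|(1+\LL)^nu\|_2$. The bound is then $O(2^{jn/p'})$, which is summable. For $j>0$ it is $O(2^{jn})$, and this holds for every exponent in $(1,2)$. Interpolation with $\|u_j\|_2\lesssim2^{-2jN}$ gives a summable bound when $N$ is large.
\end{proof}

\subsection{Waves which miss the origin}
Let $S=\{0.99\leq|x|\leq1.01\}$. Fix an even $\phi\in C_c^\infty$, supported in $0.99\leq|\mu|\leq1.01$, with $\sum_{j\in\Z}\phi(1.01^{-j}\mu)^2=1$ for $\mu\neq0$. Fix an even $\zeta\in C_c^\infty((-0.5,0.5))$ equal to $1$ on $[0,0.45]$. For $h\in\{1.01^{-j}:j\geq0\}$ put
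\[
e^0=(1,0),\qquad e^1=(0,h),\qquad e^\pm=\tfrac12(e^0\pm e^1),
\]
so that $R_{e^0}=|x|$ and $R_{e^1}=h\sqrt\LL$. Define
\[
B_h^-=\phi(R_{e^1})\zeta(R_{e^+})\phi(R_{e^1})\one_S,\qquad B_h^+=\phi(R_{e^1})^2\one_S-B_h^- .
\]
Then $\one_S=B^{\rm low}+\sum_h(B_h^++B_h^-)$, where $B^{\rm low}=\phi^{\rm low}(\sqrt\LL)\one_S$ and $\phi^{\rm low}\in C_c^\infty$. Lemma \ref{lem:crude} and \eqref{kernel} give, for $1<p<\infty$,
\begin{equation}\label{crude}
\|\Omega_+B^{\rm low}\|_{p\to p}\leq C_p,\qquad\|\Omega_+B_h^\pm\|_{p\to p}\leq C_ph^{-C_p}.
\end{equation}

\begin{proposition}\label{prop:out}
For each choice of sign and $1<p<\infty$, the finite sums $\sum_h\Omega_\pm B_h^\pm$ are uniformly bounded on $L^p$.
\end{proposition}

\begin{proof}
Say that an operator $B$ {\it lives in} $\{R_e\in I\}$ if $(1-\one_I(R_e))B=O(h^\infty)$. For $|\det(e,e')|\leq h$, Lemma \ref{lem:tri} gives two rules, each valid up to an arbitrarily small fixed enlargement of the sets. If $B$ lives in $\{R_e\in I\}$, then so does $\psi(R_{e'})B$ for even $\psi\in C_c^\infty$. If $B$ also lives in $\{R_{e'}\leq\beta\}$, then it lives in $\{\dist(R_{e+\lambda e'},I)\leq|\lambda|\beta\}$. Since $e^-=e^0-e^+$, these rules show that $B_h^\pm$ lives in each of the sets
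\begin{equation}\label{lives}
\{|R_{e^0}-1|\leq0.02\},\qquad\{|R_{e^1}-1|\leq0.02\},\qquad\{R_{e^\pm}\geq0.44\}.
\end{equation}
Complex conjugation exchanges the two signs in \eqref{lives}, so the same argument applies to both. We give it for the sign $+$.

By the second rule, $B_h^+$ lives in $\{R_{e^1-e^0}\leq2.05\}$. Let $e(t)=e^0+t(e^1-e^0)$ for $0\leq t\leq1$. We apply the second rule again, starting from $e(\frac12)=e^+$ if $|t-\frac12|\leq\frac18$, and from the nearer of $e^0,e^1$ otherwise. It shows that $B_h^+$ lives in $\{R_{e(t)}\geq\frac16\}$. By \eqref{cov}, the operator $U(th)M_{-1/h}B_h^+$ therefore lives in $\{|x|\geq\frac16\}$ and in $\{h\sqrt\LL\leq3\}$.

Fix an integer $m\geq100/\eta$. We conclude that
\[
U(h)M_{-1/h}B_h^+=\Big[U(h/m)\chi(h\sqrt\LL/3)\big(1-\chi(12x)\big)\Big]^mM_{-1/h}B_h^++O(h^\infty).
\]
By \eqref{speed} and a rescaling of \eqref{local}, the bracket equals $Y_h+O(h^\infty)$, where
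\[
Y_h=\sum_\iota G_\iota(12x)\,U_\iota(h/m)\chi(h\sqrt{\LL_\iota}/3)\,(\overline{G_\iota}\omega_\iota)(12x).
\]
Let $t_j=jh/m$. By \eqref{Omega}, $\Omega_+B_h^+=Z_hB_h^++O(h^\infty)$, where
\[
Z_h=M_{1/h}Z_{h,m}\cdots Z_{h,1}M_{-1/h},\qquad Z_{h,j}=U_0(-t_j)Y_hU_0(t_{j-1}).
\]
Each summand of $Z_{h,j}$ is the product of two operators of the form \eqref{mikhlin} and of
\[
\Omega_\iota(t_j)\,\chi(h\sqrt{\LL_\iota}/3)\,\Omega_\iota(t_{j-1})^{-1}.
\]
As families indexed by $h$, all these factors act boundedly on $L^p(\ell^2)$. For the Mikhlin multipliers and the spectral cutoffs this follows from the vector-valued Calder\'on-Zygmund and maximal inequalities. For $\Omega_\iota(t_j)^{\pm1}$ it follows from the Marcinkiewicz-Zygmund theorem, because by \eqref{Omega} these are one fixed bounded operator conjugated by unimodular functions. Hence $(Z_h)_h$ is bounded on $L^p(\ell^2)$ for all $1<p<\infty$.

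By \eqref{crude} and interpolation, the error $\Omega_+B_h^+-Z_hB_h^+$ is $O(h^\infty)$ on $L^p$ as well. Finally, $\Omega_+B_h^+f$ has Fourier support in $\{h\xi\in S\}$, since $\Omega_+$ intertwines $\LL$ and $-\Delta$. The square function estimates for $-\Delta$ and for $\LL$ now give
\[
\Big\|\sum_h\Omega_+B_h^+f\Big\|_p\lesssim\Big\|\Big(\sum_h|Z_hB_h^+f|^2\Big)^{\frac12}\Big\|_p+\|f\|_p
\lesssim\Big\|\Big(\sum_h|\phi(h\sqrt\LL)\one_Sf|^2\Big)^{\frac12}\Big\|_p+\|f\|_p\lesssim\|f\|_p. \qedhere
\]
\end{proof}

\subsection{Passage through the origin}

\begin{lemma}\label{lem:S}
The operator $\FF^2$ is bounded on $L^p$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
Fix a nonzero real $\vartheta\in C_c^\infty((0.99,1.01))$ and consider data $f=\vartheta(|x|)F(x/|x|)$. We claim that $F\mapsto B_h^-f$ is $O(h^\infty)$ from $L^2(\mathbb S^{n-1})$ to $L^2$. All the operators preserve the angular modes, so it suffices to prove this for $F=\psi_j$, uniformly in $j$.

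Cut $f$ into $O(h^{-1/2})$ pieces $f_l$ by smooth radial bumps adapted to intervals $|r-r_l|\leq h^{1/2}$. Put $y=h^2\mu_j/r_l^2$. On this mode,
\[
R_e^2=(e_0r-ie_1\partial_r)^*(e_0r-ie_1\partial_r)+e_1^2\mu_jr^{-2}.
\]
Hence, for every $N$,
\[
\|(R_{e^1}^2-y)^Nf_l\|_2+\|(4R_{e^+}^2-r_l^2-y)^Nf_l\|_2\leq C_Nh^{N/2}(1+y)^N .
\]
If $|y-1|\geq0.1$, this gives $\phi(R_{e^1})f_l=O(h^\infty)$. Otherwise $f_l$ lives in $\{R_{e^+}\geq0.6\}$, and $\zeta(R_{e^+})\phi(R_{e^1})f_l=O(h^\infty)$ by Lemma \ref{lem:tri}. This proves the claim.

By \eqref{crude} and interpolation, $\|\Omega_+B_h^-f\|_p\leq C_ph\|F\|_p$. Together with Proposition \ref{prop:out}, this gives $\|\Omega_+f\|_p\lesssim\|F\|_p$. By conjugation, $\|\Omega_-f'\|_{p'}\lesssim\|F'\|_{p'}$ for $f'=\vartheta F'$. Since $\FF_0^2$ is a multiple of the reflection $x\mapsto-x$,
\[
|\langle\FF^2f,f'\rangle|=|\langle\FF_0^2\Omega_+f,\Omega_-f'\rangle|\lesssim\|F\|_p\|F'\|_{p'} .
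\]
The lemma follows, because $\FF^2$ acts only on the angular variable.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:wave}}
We have $\Omega_+=\FF_0^{-2}\Omega_-\FF^2$, and $\FF^2$ commutes with $B_h^-$. Thus
\[
\Omega_+\one_S=\Omega_+B^{\rm low}+\sum_h\Omega_+B_h^++\FF_0^{-2}\Big(\sum_h\Omega_-B_h^-\Big)\FF^2
\]
is bounded on $L^p$ for all $1<p<\infty$. Let $S_j=\{2^j\leq|x|<2^{j+1}\}$. Since $\Omega_+$ commutes with dilations, the operators $\one_{S_i}\Omega_+\one_{S_j}$ are uniformly bounded on each $L^p$. On $L^2$, Lemma \ref{lem:L2} gives
\[
\|\one_{S_i}\Omega_+\one_{S_j}\|=\|\one_{[2^i,2^{i+1})}(|D|)\one_{[2^j,2^{j+1})}(\sqrt\LL)\|\lesssim2^{-|i-j|/2}.
\]
By interpolation, their $L^p$ norms decay exponentially in $|i-j|$. Young's inequality on $\ell^p(\Z)$ completes the proof. \qed

\section{Kernel estimates on a dyadic time interval}

By Theorem \ref{thm:wave}, \eqref{Omega} and \eqref{inversion}, the operators
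\begin{equation}\label{bounded}
\Omega(t)^{\pm1},\qquad\Omega(t,s),\qquad\FF_0\Omega(t,s)\FF_0^{-1},\qquad\FF\Omega(t)^{-1}\FF_0^{-1}\qquad(s,t>0)
\end{equation}
are uniformly bounded on $L^p$ for $1<p<\infty$. Also, $\FF^{\pm1}$ maps $L^{p'}$ to $L^p$ for $2\leq p<\infty$.

With $\hat f(b)=\int e^{-ia\cdot b}f(a)\,da$, we define the {\it amplitude} $\sigma_{t,s}\in\mathcal S'(\R^{2n})$ by
\[
\widehat{\Omega(t,s)f}(b)=\int e^{-ia\cdot b}\sigma_{t,s}(a,b)f(a)\,da .
\]
It records the effect of the field, between the times $s$ and $t$, on the trajectory
\[
\ell(u)=a+ub .
\]
Let $\Pi f(x)=e^{ib\cdot(x-a)}f(x-a)$. The operator $\Pi^{-1}\Omega(t,s)\Pi$ has amplitude $\sigma_{t,s}(a+\cdot,b+\cdot)$. Put $\chi_r=\chi(\cdot/r)$, and define $\delta_k$ by $\hat\delta_k=\chi_k$. Then
\begin{equation}\label{mollify}
\langle\Omega(t,s)\Pi\delta_k,\Pi\chi_r\rangle=\iint e^{-ia'\cdot b'}\sigma_{t,s}(a+a',b+b')\delta_k(a')\delta_r(b')\,da'db',
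\end{equation}
which converges to $\sigma_{t,s}(a,b)$ in $\mathcal S'$ as $k,r\to\infty$. Transposing $\FF_0\Omega(t,s)$ and using \eqref{inversion}, we find that
\begin{equation}\label{swap}
\sigma_{t,s}(a,b)=\tilde\sigma_{1/s,1/t}(b,a),
\end{equation}
where $\tilde\sigma$ corresponds to the opposite fluxes.

\begin{proposition}\label{prop:holder}
There is $0<\kappa\leq\frac14$ such that the amplitudes $\sigma_{t,s}$, $\frac12\leq s\leq t\leq2$, form a bounded set in the H\"older space $C^{2\kappa}(\R^{2n})$.
\end{proposition}

Let $\tau_w=e^{iw\cdot D}$. By interpolation with $L^2$, the proposition implies that
\begin{equation}\label{gain}
\|\FF_0[\tau_w,\Omega(t,s)]\|_{p'\to p}+\|\FF_0[e^{iw\cdot x},\Omega(t,s)]\|_{p'\to p}\leq C|w|^\kappa,\qquad4\leq p<\infty,
\end{equation}
for the same $s,t$. It is essential that $\kappa$ does not depend on $p$.

We prove Proposition \ref{prop:holder} by induction on the number of planes. In the rest of this section the planes span $\R^n$, \eqref{gain} holds for every $\LL_\iota$, and $8\leq p<\infty$. For $J=[s,t]\subset[\frac12,2]$ let
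\[
\DD(J)=U(-t)\tau_wU(t)-U(-s)\tau_wU(s)=\Omega(t)^{-1}[\tau_w,\Omega(t,s)]\Omega(s).
\]
This is additive in $J$. By \eqref{bounded} and the induction hypothesis,
\begin{equation}\label{hyp}
\|\FF_\iota\DD_\iota(J)\|_{p'\to p}\leq C_p|w|^\kappa .
\end{equation}

\subsection{One step away from the origin}

\begin{lemma}\label{lem:step}
Let $J=[s,t]\subset[\frac12,2]$ and $\beta,\beta'\geq|w|/\eta$, and suppose that $h=(t-s)/(\beta\beta')\in(0,1]$. Put $e=(1,t)/\beta'-(1,s)/\beta$ and $\Psi=\chi(R_e/\eta)$. Then
\[
\Psi\DD(J)\Psi\big(1-\chi(R_{(1,s)}/\beta)\big)=T+O(h^\infty),\qquad\|\FF T\|_{p'\to p}\leq C_p\Big(|w|^\kappa+\frac{|w|}\beta+\frac{|w|}{\beta'}\Big).
\]
\end{lemma}

\begin{proof}
Let $V=U(s)\Psi U(-s)$ and $V'=U(t)\Psi U(-s)$. The operator in question is
\[
U(-s)\big[V'^*\tau_wV'-V\tau_wV\big]\sum_\iota\omega_\iota(x/\beta)\,U(s).
\]
Put $\lambda=\beta^2/(t-s)-1/h$ and $\lambda'=\beta'^2/(t-s)-1/h$. By \eqref{rep} and \eqref{cov},
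\[
\Lambda_\beta^{-1}V\Lambda_\beta=M_{-\lambda}\chi(h\sqrt\LL/\eta)M_\lambda,\qquad
\Lambda_{\beta'}^{-1}V'\Lambda_\beta=M_{\lambda'}U(h)\chi(h\sqrt\LL/\eta)M_\lambda .
\]
By \eqref{speed}, both operators have radius $3\eta$, up to $O(h^\infty)$. The rescaled translations have radius $\eta$. So a function supported in $\supp\omega_\iota$ never leaves $\Gamma_\iota$, and \eqref{local} applies to each factor. This gives the asserted identity with
\[
T=\sum_\iota\big[U(-s)G_\iota(x/\beta)U_\iota(s)\big]\,\Psi_\iota\big(\DD_\iota(J)+N_\iota(t,\beta')-N_\iota(s,\beta)\big)\Psi_\iota\,\big[U_\iota(-s)(\overline{G_\iota}\omega_\iota)(x/\beta)U(s)\big],
\]
where
\[
N_\iota(s,\beta)=U_\iota(-s)\Big(\overline{G_\iota}\big(\tfrac x\beta\big)G_\iota\big(\tfrac{x+w}\beta\big)-1\Big)\tau_wU_\iota(s).
\]
By \eqref{mikhlin} and \eqref{bounded}, the last bracket in $T$ is bounded on $L^{p'}$, and $N_\iota(s,\beta)$ has norm $O(|w|/\beta)$ on $L^{p'}$. For the first bracket,
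\[
\FF\big[U(-s)G_\iota(x/\beta)U_\iota(s)\big]\FF_\iota^{-1}=M_s\Omega_-^{-1}G_\iota(-D/\beta)\Omega_{\iota,-}M_{-s}
\]
is bounded on $L^p$. The operators $\Psi_\iota$ and $\FF_\iota\Psi_\iota\FF_\iota^{-1}$ are bounded on $L^{p'}$ and $L^p$ respectively. We conclude by \eqref{hyp}.
\end{proof}

\subsection{The gain on wave packets}

\begin{lemma}\label{lem:packet}
There is $c>0$ with the following property. Fix $\varphi_1,\varphi_2\in\mathcal S$. For $\rho\geq1$ put $g_1=\Pi[\rho^n\varphi_1(\rho\,\cdot)]$ and $g_2=\Pi[\varphi_2(\cdot/\rho)]$. Then
\[
|\langle[\tau_w,\Omega(t,s)]g_1,g_2\rangle|\leq C\rho^{-c},
\]
uniformly in $a,b\in\R^n$, $|w|\leq1/\rho$ and $\frac12\leq s\leq t\leq2$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is large. The pairing equals $\langle\DD([s,t])f_1,f_2\rangle$, where $f_1=\Omega(s)^{-1}g_1$ and $f_2=\Omega(t)^{-1}g_2$. By \eqref{bounded},
\begin{equation}\label{norms}
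\|f_1\|_{p'}+\|\FF f_2\|_{p'}\leq C_p\rho^{n/p},\qquad\|f_1\|_2+\|f_2\|_2\lesssim\rho^{n/2}.
\end{equation}

{\bf Step 1: localization.} We claim that for $e\neq0$, $L\geq1$ and $j=1,2$,
\begin{equation}\label{tail}
\big\|\one\big(\big|R_e-|e_0a+e_1b|\big|\geq L|e|\big)f_j\big\|_2\lesssim\rho^{C_0}L^{-1/2},
\end{equation}
where $C_0$ depends only on $n$. Take $j=1$; the other case is the same with $t$ in place of $s$. The function $v=U(s)f_1=U_0(s)g_1$ is a Schwartz function. Its images under fixed polynomials in $x-\ell(s)$ and $D-b$ are bounded in $L^2\cap L^\infty$ by powers of $\rho$. Put $z=e_0a+e_1b$. By \eqref{cov}, $U(s)R_e^2U(-s)$ acts on $\Theta_\epsilon v$ as $(z+Y)^2$, where
\[
Y=e_0(x-\ell(s))+(e_1-se_0)(D-\A-b).
\]
Hence $\|v-\Theta_\epsilon v\|_2\lesssim\rho^{C_0}\epsilon$ and
\[
\|((z+Y)^2-|z|^2)\Theta_\epsilon v\|_2\lesssim\rho^{C_0}\big(|z||e|\epsilon^{-1}+|e|^2\epsilon^{-2}\big).
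\]
On the spectral set in \eqref{tail} we have $|R_e^2-|z|^2|\geq L|e|\max(|z|,L|e|)$. The choice $\epsilon=L^{-1/2}$ proves the claim.

From now on $L=\rho^{2(C_0+n+1)}$. Discarding a tail as in \eqref{tail} changes our pairings by $O(\rho^{-1})$, and we do so only a bounded number of times.

{\bf Step 2: times at which $\ell$ is far from the origin.} Let $K$ be a large constant, and let $I=\{u\in[s,t]:|\ell(u)|\leq KL\}$. This is an interval, and $(|b|+L)|I|\lesssim L$. The direction of $\ell(u)$ moves monotonically along a half-circle. So the rest of $[s,t]$ is covered by boundedly many nonoverlapping intervals $J=[r,r']$, on which $|\ell|\geq KL$ and $\ell/|\ell|$ varies by at most $\eta/8$.

Apply Lemma \ref{lem:step} to $J$, with $\beta=|\ell(r)|/4$ and $\beta'=|\ell(r')|/4$. Then $|e_0a+e_1b|\leq\eta/2$, $L|e|\leq\eta/2$ and $h\leq L^{-2}$. By \eqref{tail} we can insert the three cutoffs of that lemma. We obtain
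\[
|\langle\DD(J)f_1,f_2\rangle|\leq C_p\rho^{2n/p-\kappa}.
\]

{\bf Step 3: decomposition on $I$.} Put $\delta=\min(\frac\kappa2,\frac1{20n})$ and $k_0=\rho^{2\delta}$. Let $q_{k_0}=\chi(\cdot/k_0)$, and let $q_k=\chi(\cdot/k)-\chi(2\,\cdot/k)$ for $k=2k_0,4k_0,\dots$. We decompose $f_1$ and $f_2$ by means of $1=\sum_kq_k(\sqrt\LL)$. By \eqref{tail} we need only keep those $k$ for which $\supp q_k$ meets $[|b|-L,|b|+L]$. There are $O(\log\rho)$ of them, and they satisfy $k|I|\lesssim L$.

By \eqref{tail} again, we may replace $f_1$ and $f_2$ by sums of $O(L)$ pieces
\[
f=\one_{[a_0,a_0+1)}(|x|)f_1,\qquad f'=\one_{[b_0,b_0+1)}(\sqrt\LL)f_2,\qquad a_0,b_0\in\{0,1,2,\dots\}.
\]
Put $\mathcal N=\|f\|_{p'}\|\FF f'\|_{p'}$. By H\"older's inequality and \eqref{norms}, the sum of $\mathcal N$ over all pairs of pieces is at most $C_p(L\rho^n)^{2/p}$. Let $Q_j=q_{k_j}(\sqrt\LL)$ and $k=\max(k_1,k_2)$. We will prove that
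\begin{equation}\label{block}
|\langle Q_2\DD(I)Q_1f,f'\rangle|\leq C_p\rho^{-\delta/4}(\log\rho)\,\mathcal N+O(\rho^{-\infty}).
\end{equation}
Since $\delta$ does not depend on $p$, the lemma then follows by taking $p$ large.

We omit the errors $O(\rho^{-\infty})$ from now on. Let $J=[r,r']\subset I$, and let $\beta\geq\rho^{-\delta}$ satisfy $k|J|\leq\eta\beta/2$. Note that $k_j\beta\geq\rho^\delta$. Write $P=\chi(R_{(1,r)}/\beta)$. Then
\begin{align}
|\langle Q_2\DD(J)Q_1(1-P)f,f'\rangle|&\lesssim\rho^{-\kappa}\mathcal N,\label{far}\\
|\langle Q_2\DD(J)Q_1Pf,f'\rangle|&\lesssim\|\DD(J)Q_1\|\,\beta^{n(1-\frac2p)}\mathcal N.\label{near}
\end{align}
Indeed, \eqref{far} is Lemma \ref{lem:step} with $\beta'=\beta$, since then $\Psi Q_j=Q_j$ and $h\leq\rho^{-\delta}$. For \eqref{near}, observe that
\[
U(r)Q_2\DD(J)Q_1U(-r)=Q_2U(-|J|)\tau_wU(|J|)Q_1-Q_2\tau_wQ_1
\]
has radius $O(\beta)$ up to $O(\rho^{-\infty})$, by \eqref{speed}. So only the values of $U(r)f$ and $U(r)f'$ on a ball $|x|\lesssim\beta$ matter. We apply H\"older's inequality on this ball, with $\|U(r)f\|_p\lesssim\|f\|_{p'}$ and $\|U(r)f'\|_p\lesssim\|\FF f'\|_{p'}$.

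{\bf Step 4: proof of \eqref{block} for $k=k_0$.} By Lemma \ref{lem:L2},
\[
\|\DD(I)Q_1\|\leq2\|(\tau_w-1)Q_1\|\lesssim\inf_{L'\geq1}\big(|w|k_0L'+L'^{-1/2}\big)\lesssim(k_0/\rho)^{1/3}.
\]
Use \eqref{far} and \eqref{near} with $J=I$ and $\beta=4k_0/\eta$. This suffices, because $(k_0/\rho)^{1/3}k_0^n\leq\rho^{-\delta}$.

{\bf Step 5: proof of \eqref{block} for $k>k_0$.} First let $J\subset I$ be short, in the sense that $k|J|\lesssim\rho^{\delta/4}$. Cut it into $O(\rho^{5\delta/4})$ intervals to which \eqref{far} and \eqref{near} apply with $\beta=\rho^{-\delta}$. Since $n(1-\frac2p)\geq\frac32$, we get
\begin{equation}\label{short}
|\langle Q_2\DD(J)Q_1f,f'\rangle|\lesssim\rho^{5\delta/4}\big(\rho^{-\kappa}+\rho^{-3\delta/2}\big)\mathcal N\lesssim\rho^{-\delta/4}\mathcal N .
\end{equation}

For a function $\theta$ of bounded variation supported in $[r,r']\subset I$, put
\[
\DD(\theta)=-\int U(-u)\tau_wU(u)\,d\theta(u)=-\int\DD([r,u])\,d\theta(u).
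\]
Then $\DD(\one_I)=\DD(I)$. Let $\TT$ consist of the endpoints of $I$ and, if $b_0>0$, of the point $a_0/b_0$. A Whitney decomposition relative to $\TT$ writes $\one_I$ as a sum of $O(\log\rho)$ functions $\theta$, each of variation $O(1)$, of two kinds. Those of the first kind are supported in short intervals, and \eqref{short} covers them. Those of the second kind are smooth bumps adapted to intervals $J=[r,r']\subset I$ with
\[
k|J|=\eta\beta/2,\qquad\beta\geq\rho^{\delta/4},\qquad\dist(J,\TT)\geq100\beta/k .
\]
For such a bump, \eqref{far} bounds the part containing $1-P$. We finish by showing that $\langle\DD(\theta)Q_1Pf,Q_2f'\rangle=O(\rho^{-\infty})$.

Let $\xi_1$ and $\xi_2$ range over the spectral supports of $Q_1Pf$ and $Q_2f'$ with respect to $\sqrt\LL$. Then $\xi_2\in[b_0,b_0+1]$ and $\max(\xi_1,\xi_2)\geq k/2$. If $b_0\leq k/8$, it follows that $|\xi_1-\xi_2|\geq1$. If $b_0>k/8$, then $|a_0-rb_0|\geq12\beta$. Apply Lemma \ref{lem:tri} with $e=(1,0)/\beta$, $e'=(1,r)/\beta$ and $\lambda=-1$. It shows that $|r\xi_1-a_0|\leq4\beta$, after we remove from $Pf$ a term of size $O(\rho^{-\infty})$. So again $|\xi_1-\xi_2|\geq1$.

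In both cases $|\xi_1^2-\xi_2^2|/2\geq k/4$. Hence the bounded function
\[
u\mapsto\langle\tau_wU(u)Q_1Pf,U(u)Q_2f'\rangle
\]
has no frequencies in $(-k/4,k/4)$. Since $k|J|\gtrsim\rho^{\delta/4}$, its integral against $\theta'$ is $O(\rho^{-\infty})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:holder}]
Let $\sigma^\rho(a,b)$ be the quantity \eqref{mollify} with $k=r=\rho$, and let $T=\Pi^{-1}\Omega(t,s)\Pi$. The functions $e^{i\xi_j}-1$, $1\leq j\leq n$, have no common zero on $\supp(\chi_2-\chi_1)$. Therefore
\[
\delta_{2\rho}-\delta_\rho=\sum_{j=1}^n(\tau_{w_j}-1)v_j,\qquad v_j=\rho^n\varphi_j(\rho\,\cdot),\quad|w_j|=1/\rho,
\]
with fixed $\varphi_j\in\mathcal S$. It follows that
\[
\langle T(\delta_{2\rho}-\delta_\rho),\chi_{2\rho}\rangle=\sum_j\langle[T,\tau_{w_j}]v_j,\chi_{2\rho}\rangle+\sum_j\langle Tv_j,(\tau_{-w_j}-1)\chi_{2\rho}\rangle .
\]
The first sum is $O(\rho^{-c})$ by Lemma \ref{lem:packet}, since $\Pi$ and $\tau_w$ commute up to a phase. The second is $O(\rho^{2n/p-2})$ by \eqref{bounded}. By \eqref{swap}, the same argument bounds $\langle T\delta_\rho,\chi_{2\rho}-\chi_\rho\rangle$. Thus $\|\sigma^{2\rho}-\sigma^\rho\|_\infty\lesssim\rho^{-c}$ for some $c>0$.

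Since $\sigma^1$ is bounded, $\sigma_{t,s}$ is bounded, and $\|\sigma_{t,s}-\sigma^\rho\|_\infty\lesssim\rho^{-c}$. Then \eqref{mollify} gives $\|\nabla\sigma^\rho\|_\infty\lesssim\rho$. These two bounds imply uniform H\"older continuity.
\end{proof}

\section{Proof of Theorem \ref{thm:disp}}

We show that $\sigma_{t,s}$ is bounded uniformly in $0<s\leq t$. Fix $(a,b)$, and put
\[
T(t,s)=\Pi^{-1}\Omega(t,s)\Pi,\qquad Z=t/s,\qquad\sigma^\rho_{t,s}=\langle T(t,s)\delta_{\rho/\sqrt s},\chi_{\rho\sqrt t}\rangle\quad(\rho\geq1).
\]
No constant below depends on $(a,b)$. We use the scaling relation $\sigma_{r^2t,r^2s}(ra,b/r)=\sigma_{t,s}(a,b)$.

\subsection{An estimate with a small loss}

\begin{lemma}\label{lem:eps}
Let $4\leq p<\infty$, $k\geq\rho/(2\sqrt s)$ and $r\geq\rho\sqrt t/2$. Then
\begin{equation}\label{cut}
\begin{split}
\|\FF_0(1-\chi_r)T(t,s)\delta_k\|_p&\leq C_p\rho^{-\kappa}k^{n/p},\\
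\|(1-\chi_k(D))T(t,s)^*\chi_r\|_p&\leq C_p\rho^{-\kappa}r^{n/p}.
\end{split}
\end{equation}
Moreover $\sigma_{t,s}$ is continuous, and for every $\varepsilon>0$,
\begin{equation}\label{eps}
|\sigma_{t,s}(a,b)|\leq C_\varepsilon Z^\varepsilon,\qquad|\sigma_{t,s}(a,b)-\sigma^\rho_{t,s}|\leq C_\varepsilon\rho^{-\kappa/2}Z^\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Write $T=T(t,s)$ as a product of factors $T(t_{j+1},t_j)$, with $t_j=\min(2^js,t)$. Expand its commutators by the Leibniz rule. The partial products are uniformly bounded by \eqref{bounded}, and the rescaled bounds \eqref{gain} form a geometric series. Hence
\[
\|\FF_0[\tau_w,T]\|_{p'\to p}\leq C_p(|w|/\sqrt s)^\kappa,\qquad\|\FF_0[e^{iw\cdot x},T]\|_{p'\to p}\leq C_p(|w|\sqrt t)^\kappa .
\]
By Fourier inversion, $\FF_0[\chi_r,T]$ and $\FF_0[\chi_k(D),T]$ are $O(\rho^{-\kappa})$ from $L^{p'}$ to $L^p$. Since $kr\gtrsim\rho^2$, we also have $\|(1-\chi_r)\delta_k\|_{p'}\lesssim\rho^{-1}k^{n/p}$ and $\|(1-\chi_k(D))\chi_r\|_p\lesssim\rho^{-1}r^{n/p}$. This proves \eqref{cut}.

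Next, $\chi_{2r}-\chi_r=(1-\chi_{r/2})(\chi_{2r}-\chi_r)$, and likewise for $\delta_{2k}-\delta_k$ on the Fourier side. So \eqref{cut} gives
\[
|\sigma^{2\rho}_{t,s}-\sigma^\rho_{t,s}|\leq C_p\rho^{-\kappa}(\rho^2\sqrt Z)^{n/p}.
\]
Also $|\sigma^1_{t,s}|\leq C_pZ^{n/(2p)}$ by \eqref{bounded}. Take $p$ large and sum over dyadic multiples of $\rho$.
\end{proof}

\subsection{Time intervals without transitions}

\begin{lemma}\label{lem:quiet}
Let $Z\geq2$, $K,B\geq1$ and $\EE'\subset\EE$. Assume that
\begin{gather*}
|a^E|\leq K\sqrt s\ \text{ and }\ |b^E|\leq K/\sqrt t\qquad\text{for }E\in\EE',\\
|\ell(u)^E|\geq B\sqrt u\qquad\text{for }E\in\EE\setminus\EE',\ s\leq u\leq t.
\end{gather*}
There are $c,C>0$, depending only on $\LL$, such that:
\begin{itemize}
\item[(i)] if $\EE'=\emptyset$, then $\big|\sigma_{t,s}(a,b)-\exp\big(i\int_s^t\A(\ell(u))\cdot b\,du\big)\big|\leq C(KZ)^CB^{-c}$;
\item[(ii)] if $\EE'\neq\emptyset$, then $|\sigma_{t,s}(a,b)|\leq CK^CZ^{-c}+C(KZ)^CB^{-c}$.
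\end{itemize}
\end{lemma}

\begin{proof}
By scaling, $s=1$ and $t=Z$. A prime marks the objects attached to $\EE'$, and $F$ is the span of $\EE'$. Thus $|a^F|\lesssim K$ and $|b^F|\lesssim K/\sqrt t$. We have $\sigma_{t,1}^\rho=\langle U(t-1)v_1,v_2\rangle$, where $v_1=U_0(1)\Pi\delta_\rho$ and $v_2=U_0(t)\Pi\chi_{\rho\sqrt t}$.

Put $Y=K\rho Z$, $\epsilon=B^{-1/2}$ and $v(u)=U'(u-1)\Theta'_\epsilon v_1$. Then $\|v_1-v(1)\|_2\lesssim Y^C\epsilon$. The flow $U'$ is free in the variable of $F^\perp$. In the variable of $F$ it conserves $\|(D-\A')^Fv\|_2$, and this quantity bounds the growth rate of $\|x^Fv\|_2$. Therefore
\[
\|(D-\A'-b)v(u)\|_2+\|(x-\ell(u))v(u)\|_2\lesssim Y^C/\epsilon,\qquad1\leq u\leq t.
\]
In the tube $|x-\ell(u)|\leq B/2$, the field $\A-\A'$ is curl-free and $O(1/B)$. Let $\Phi(u,x)$ be its integral along $\ell|_{[1,u]}$ followed by the segment from $\ell(u)$ to $x$. Then $\nabla\Phi=\A-\A'$ and $\partial_u\Phi=0$. Set
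\[
\tilde v=e^{i\Phi}\chi\big(4(x-\ell(u))/B\big)v .
\]
The function $(i\partial_u-\frac12\LL)\tilde v$ is bounded pointwise by $CB^{-1}|(D-\A'-b)v|+CB^{-2}|v|$. Also $|\tilde v-e^{i\Phi(u,\ell(u))}v|\lesssim B^{-1}|x-\ell(u)||v|$. Duhamel's formula now gives
\[
\sigma^\rho_{t,1}=e^{i\Phi(t,\ell(t))}\sigma'^\rho_{t,1}+O(Y^CB^{-1/2}).
\]
Take $\rho$ to be a small power of $B$, and apply \eqref{eps} to both families. We obtain
\[
\sigma_{t,1}(a,b)=e^{i\Phi(t,\ell(t))}\sigma'_{t,1}(a,b)+O\big((KZ)^CB^{-c}\big).
\]
If $\EE'=\emptyset$, then $\sigma'_{t,1}=1$, and (i) follows.

Otherwise we compute $\sigma'_{t,1}$ in the space $F$, of dimension $d$. There, for each $N$,
\[
\|\langle x\rangle^Nv_1\|_2\lesssim(K\rho)^{C_N},\qquad\|\langle x/\sqrt t\rangle^Nv_2\|_2\lesssim(K\rho)^{C_N}t^{d/4}.
\]
By \eqref{rep}, \eqref{small} and a dyadic summation, $|\sigma'^\rho_{t,1}|\lesssim(K\rho)^Ct^{d/4-(1+\nu_1')/2}$. The exponent of $t$ is negative, because $1+\nu'_1>d/2$. Taking $\rho$ to be a small power of $t$ in \eqref{eps} gives $|\sigma'_{t,1}(a,b)|\lesssim K^Ct^{-c}$. This proves (ii).
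\end{proof}

By continuity we may assume that $a^E\neq0$ and $b^E\neq0$ for all $E$. Let
\[
\TT=\big\{|a^E|^2,\ |b^E|^{-2},\ |a^E|/|b^E|\ :\ E\in\EE\big\}.
\]
This set has at most $N_0=3\#\EE$ points. From now on, lengths and distances in $(0,\infty)$ are measured in the variable $\log u$. Thus $I=[s,t]$ has length $|I|=\log Z$. We write $\sigma(I)=\sigma_{t,s}(a,b)$.

Suppose that $\dist(I,\TT)\geq d\geq1$. For $u\in I$, any two of the numbers $1$, $|a^E|/\sqrt u$ and $|b^E|\sqrt u$ differ by a factor of at least $e^{d/2}$, and their order does not change on $I$. If $1$ is the largest, we put $E$ in $\EE'$. If not, then $|\ell(u)^E|\geq\frac12e^{d/2}\sqrt u$ on $I$. Hence
\begin{equation}\label{dichotomy}
\text{the assumptions of Lemma \ref{lem:quiet} on $a,b$ hold with }K=1,\ B=\tfrac12e^{d/2}.
\end{equation}

\begin{lemma}\label{lem:split}
Every sufficiently long interval $I$ contains two disjoint intervals $I_-$ and $I_+$, with $\frac14|I|\leq|I_\pm|\leq\frac23|I|$, such that
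\[
|\sigma(I)|\leq|\sigma(I_-)||\sigma(I_+)|+Ce^{-c|I|}.
\]
\end{lemma}

\begin{proof}
Let $I=[s,t]$ and $c_0=1/(6N_0+6)$. Choose $u$ in the middle third of $I$ with $\dist(u,\TT)\geq c_0|I|$. For small constants $0<\delta'\ll\delta\ll c_0$, put
\[
s'=uZ^{-\delta},\quad t'=uZ^\delta,\quad\rho=Z^{\delta'},\qquad I_-=[s,s'],\quad I_+=[t',t].
\]
Consider the box $|a'|\leq2\rho\sqrt{s'}$, $|b'|\leq2\rho/\sqrt{t'}$. By \eqref{dichotomy}, Lemma \ref{lem:quiet} applies on $[s',t']$ at each point $(a+a',b+b')$, with the same $\EE'$, with $K=3\rho$, and with $B=Z^{c_0/8}$. In case (i), the line integral of $\A$ varies by $O(\rho/B)$ over the box, since $\A$ is curl-free off $\Sigma$. Moreover $|a'\cdot b'|\leq4\rho^2Z^{-\delta}$. Choose first $\delta$ and then $\delta'$ small. In both cases there is a number $z$ with $|z|\leq1$ such that
\begin{equation}\label{const}
e^{-ia'\cdot b'}\sigma_{t',s'}(a+a',b+b')=z+O(Z^{-c})\quad\text{on the box}.
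\end{equation}

Now $\sigma_{t,s}^\rho=\langle T(t',s')f,g\rangle$, where $f=T(s',s)\delta_{\rho/\sqrt s}$ and $g=T(t,t')^*\chi_{\rho\sqrt t}$. Replace $f$ by $\tilde f=\chi_{\rho\sqrt{s'}}f$, and then replace $g$ by $\tilde g=\chi_{\rho/\sqrt{t'}}(D)g$. By \eqref{cut} and \eqref{bounded}, with $p$ large, the total error is $O(\rho^{-\kappa}Z^\varepsilon)$. H\"older's inequality and \eqref{bounded} also give $\|\tilde f\|_1+\|\FF_0\tilde g\|_1\leq C_\varepsilon Z^\varepsilon$.

The product $\supp\tilde f\times\supp\FF_0\tilde g$ lies in the box. So \eqref{const} yields
\[
\langle T(t',s')\tilde f,\tilde g\rangle=z\Big(\int\tilde f\Big)\overline{\tilde g(0)}+O(Z^{2\varepsilon-c})=z\,\sigma^\rho_{s',s}\,\sigma^\rho_{t,t'}+O(Z^{2\varepsilon-c}).
\]
Finally, apply \eqref{eps} to $I$, $I_-$ and $I_+$, and take $\varepsilon$ small compared with $c$ and $\kappa\delta'$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:disp}}
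Put $\mathcal M(I)=\log\max(1,|\sigma(I)|)$, and let $C_1$ be a large constant. Call $I$ {\it terminal} if $|I|\leq C_1$ or $\dist(I,\TT)\geq C_1|I|$. A terminal interval satisfies $\mathcal M(I)\leq Ce^{-c|I|}$. This follows from \eqref{eps} if $|I|\leq C_1$, and from \eqref{dichotomy} and Lemma \ref{lem:quiet} otherwise. Any other interval can be split by Lemma \ref{lem:split}, and then
\[
\mathcal M(I)\leq\mathcal M(I_-)+\mathcal M(I_+)+Ce^{-c|I|}.
\]
Starting from a nonterminal $I$, we split until only terminal intervals remain. This produces a finite tree of intervals $J$, all of length at least $C_1/4$, and
\[
\mathcal M(I)\leq C\sum_Je^{-c|J|}.
\]

Consider the intervals of the tree whose lengths lie in $[\lambda,1.4\lambda]$. They are pairwise disjoint, since each splitting reduces the length by a factor of at least $3/2$. They lie within distance $O(\lambda)$ of $\TT$, since each one is the root or has a nonterminal parent. So there are $O(N_0)$ of them, and the sum above is bounded independently of $I$, $a$ and $b$.

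We have proved that $\|\FF_0\Omega(t,s)\|_{1\to\infty}\leq C$ for all $0<s\leq t$. As $s\to0$ and $t\to\infty$, $\FF_0\Omega(t,s)$ converges strongly in $L^2$ to $\FF_0\Omega_+=\FF$. Hence $\|\FF\|_{1\to\infty}\leq C$, and \eqref{dis-s} follows from \eqref{rep}.

We pass to the wave equation by subordination, in the spirit of \cite{DPR}. Let $\psi\in C_c^\infty((\frac14,4))$ and $m(y)=e^{it\sqrt y}\psi(\sqrt y)$. By \eqref{dis-s} and \eqref{kernel}, $\|e^{iu\LL}\chi(\sqrt\LL/4)\|_{1\to\infty}\lesssim\langle u\rangle^{-n/2}$. For $|t|\geq1$, stationary phase gives $|\hat m(u)|\lesssim|t|^{-1/2}$ when $|u|\simeq|t|$, and $|\hat m(u)|\leq C_N(|t|+|u|)^{-N}$ elsewhere. For $|t|\leq1$, $\hat m$ is bounded in $L^1$. Thus
\[
\|e^{it\sqrt\LL}\psi(\sqrt\LL)\|_{1\to\infty}\lesssim\int|\hat m(u)|\langle u\rangle^{-n/2}\,du\lesssim\langle t\rangle^{-\frac{n-1}2}.
\]
By scaling, $\|e^{it\sqrt\LL}\psi(2^{-j}\sqrt\LL)\|_{1\to\infty}\lesssim2^{j\frac{n+1}2}|t|^{-\frac{n-1}2}$. Choose $\psi(\mu)$ equal to $1$, or to $1/\mu$, on $\supp\varphi$. Summing over $j$ gives \eqref{dis-w}. \qed

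\end{document}
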